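# The critical dimension of the biharmonic Alt–Caffarelli problem is five

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study minimizers of $\int|\Delta u|^2+\chi_{\{u>0\}}$ and of the singular perturbation introduced by Dipierro, Karakhanyan and Valdinoci. For $n\le4$ we prove a $C^{1,1}$ estimate that is uniform in $\varepsilon$. Under Navier conditions the minimizers then converge in $C^{2,\alpha}_{\rm loc}$, and the limit free boundary is smooth. For every $n\ge5$ we construct a minimizer that is not $C^{1,1}$, and we show that the sharp growth rate of the Hessians is $\sqrt{\log(1/\varepsilon)}$.

## 1. Introduction

Let $\beta\ge0$ be smooth and supported in $[0,1]$, with integral $1$. For $\varepsilon>0$ put $\beta_\varepsilon(t)=\varepsilon^{-1}\beta(t/\varepsilon)$ and $\mathcal B_\varepsilon(t)=\int_0^t\beta_\varepsilon$. Put $\mathcal B_0=\chi_{(0,\infty)}$, and for $\varepsilon\ge0$ let
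$$J_\varepsilon(u)=\int|\Delta u|^2+\mathcal B_\varepsilon(u).$$
A *local minimizer* is a function in $W^{2,2}_{\rm loc}$ that minimizes $J_\varepsilon$ under $C_c^\infty$ perturbations. Given a smooth bounded domain $\Omega\subset\mathbb R^n$ and $u_0\in W^{2,2}(\Omega)$, a *Navier minimizer* minimizes $J_\varepsilon$ on $u_0+(W^{2,2}\cap W^{1,2}_0)(\Omega)$.

### Previous results

Dipierro, Karakhanyan and Valdinoci [1, Theorem 1.1] showed that Navier minimizers of $J_\varepsilon$ subconverge to a minimizer of $J_0$. Their estimates are in $C^{1,\alpha}$, in $W^{2,p}$ for $p<\infty$, and in BMO for the Laplacian. In [2] they suggested that minimizers of $J_0$ should be $C^{1,1}$, and proved quadratic growth under a non-flatness hypothesis.

For $n=2$ and positive boundary data, Müller [3, 4] proved that Navier minimizers of $J_0$ are $C^{2,1}$ and that $\nabla u\ne0$ on $\{u=0\}$. An anisotropic version is in [5]. To my knowledge, neither $C^{1,1}$ regularity nor smoothness of the free boundary was decided in any dimension $n\ge3$.

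For the different functional with $\chi_{\{u\ne0\}}$, studied in [6, 7], De Philippis, Hirsch and Nahon [8] recently proved $C^{1,1}$ regularity in all dimensions. Theorem 3 below shows that this does not extend to $J_0$.

### New results

**Theorem 1.** Let $\varepsilon\in[0,1]$ and let $u$ be a local minimizer of $J_\varepsilon$ in $B_4\subset\mathbb R^n$ with $\|u\|_{L^1(B_4)}\le L$. There is $C=C(n,\beta,L)$ such that:

(a) If $n\le4$, then $\|D^2u\|_{L^\infty(B_{1/2})}\le C$.

(b) In every dimension, for distinct $x,y\in B_{1/2}$,
$$|\nabla u(x)-\nabla u(y)|\le C|x-y|\sqrt{\log\frac4{|x-y|+\varepsilon}}.$$
In particular $|D^2u|\le C\sqrt{\log(4/\varepsilon)}$ in $B_{1/2}$ if $\varepsilon>0$.

If $u_0\in W^{1,2}_0(\Omega)$, all Navier minimizers vanish. We exclude this case.

**Theorem 2.** Let $u$ be a Navier minimizer of $J_0$, and let $\Sigma=\{x\in\Omega:u(x)=0,\ \nabla u(x)=0\}$.

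(a) If $n\le4$, then $\Sigma=\emptyset$. If $n\ge5$, then $\dim_{\mathcal H}\Sigma\le n-4$.

(b) In $\Omega\setminus\Sigma$, the set $\{u=0\}$ is a $C^\infty$ hypersurface, $u\in C^{2,1}_{\rm loc}$, and
$$-2\Delta^2u=|\nabla u|^{-1}\,\mathcal H^{n-1}|_{\{u=0\}}.$$

(c) If $\varepsilon_j\to0$ and minimizers $u_j$ of $J_{\varepsilon_j}$ converge to $u$ in $L^1_{\rm loc}$, then they are bounded in $C^{2,1}_{\rm loc}(\Omega\setminus\Sigma)$. Hence they converge in $C^{2,\alpha}_{\rm loc}(\Omega\setminus\Sigma)$ for every $\alpha<1$.

The class $C^{2,1}$ is optimal, because $\nabla\Delta u$ jumps across the free boundary.

**Theorem 3.** Let $n\ge5$, $P(x)=|x|^2-nx_n^2$ and $\gamma=\frac{n-2}{2(n-1)}$. There are constants $N,a$ such that, for $\Omega=B_1$ and $u_0=NP+a$, the Navier minimizer $u$ of $J_0$ is unique and
$$\frac{u(rx)}{r^2\sqrt{\log(1/r)}}\longrightarrow c_n\big(|x|^2+\sqrt\gamma\,P(x)\big)\quad\text{in }C^1(\overline{B_1})\text{ as }r\to0,$$
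with $c_n>0$. Thus $u$ is not $C^{1,1}$ near $0$, where its free boundary has a conical singularity. For small $\varepsilon>0$, every Navier minimizer $u^\varepsilon$ of $J_\varepsilon$ with the same datum satisfies
$$\sup_{B_{1/2}}\Delta u^\varepsilon\ge c\sqrt{\log(1/\varepsilon)}.$$

So the restriction $n\le4$ and the rates in Theorem 1(b) are sharp. I do not know whether $n-4$ in Theorem 2(a) can be lowered to $n-5$.

The use of pointwise inequalities for the biharmonic kernel goes back to Frehse [9] and Caffarelli–Friedman [10], and is central in [3]. Following the quadratic part of a solution from scale to scale is an idea of Andersson, Shahgholian and Weiss [11]. Monneau and Weiss [12] used instability to exclude singular points in a second order problem.

**Conventions.** A local minimizer $u(x')$ remains one after adding dummy variables. Indeed, $\int\Delta u\,\Delta\phi=\int\Delta'u\,\Delta'\phi$ and $\|\Delta\phi\|_2\ge\|\Delta'\phi\|_2$, so minimality can be integrated over slices. We therefore assume $n\ge4$. In Sections 2–4, the constants $c,C$ depend only on $n,\beta,L$. The symbol $\simeq$ means comparability up to such constants.

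## 2. A density estimate

### Potentials

Let $\Phi$ be the radial fundamental solution of $-2\Delta^2$. With $\theta=y/|y|$ and a constant $\kappa=\kappa(n)>0$,
$$\nabla\Phi(y)=\kappa|y|^{2-n}y,\qquad D^2\Phi(y)=\kappa|y|^{2-n}\big(I-(n-2)\theta\otimes\theta\big).\tag{1}$$
Thus $\Delta\Phi=2\kappa|y|^{2-n}$ and $D^2\Phi\le\frac12(\Delta\Phi)I$.

**Lemma 4.** Let $\nu\ge0$ be a measure supported in $\overline{B_2}$, with $m(x,r):=r^{2-n}\nu(B_r(x))\le m_0$ for all $x,r$. Put $f=\Phi*\nu$ and
$$A_\nu(x,r)=\int_{|x-y|\ge r}D^2\Phi(x-y)\,d\nu(y).$$

(i) For $q<\infty$, $\big\||\cdot|^{2-n}*\nu\big\|_{L^q(B_2)}\le C_qm_0$. Moreover $f\in C^1$.

(ii) For $|\xi|\le r$,
$$|\nabla f(x+\xi)-\nabla f(x)-A_\nu(x,r)\xi|\le C\int_0^{6r}\big(m(x,s)+m(x+\xi,s)\big)ds+Cr^2\int_r^\infty m(x,s)\frac{ds}{s^2}.$$

(iii) If $\nu$ is supported in a ball of radius $r$ and $m(x,s)\le Ks/r$ for all $x,s$, then $\|D^2f\|_\infty+r^\alpha[D^2f]_{C^\alpha}\le C_\alpha K$ for $0<\alpha<1$.

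*Proof.* The potential in (i) equals $(n-2)\int_0^\infty m(x,s)\,ds/s$. Since $\|m(\cdot,s)\|_1\le Cm_0s^2$, we have $\|m(\cdot,s)\|_q\le Cm_0s^{2/q}$. For $s\ge1$ we have $m\le Cm_0s^{2-n}$. This gives the $L^q$ bound. Also
$$\int_{B_{3r}(x)}|x-y|^{3-n}d\nu(y)\le C\int_0^{6r}m(x,s)\,ds,$$
so the integral defining $\nabla f$ converges uniformly and is continuous.

The last inequality, used at $x$ and at $x+\xi$, bounds the contribution of $B_{2r}(x)$ to (ii). Outside this ball, Taylor's formula bounds the integrand by $Cr^2|x-y|^{1-n}$. This proves (ii).

In (iii), $m(x,s)\le CK\min\{s/r,(r/s)^{n-2}\}$, which bounds $D^2f$. Splitting at $|y-x|=2|\xi|$ gives $|D^2f(x+\xi)-D^2f(x)|\le CK\frac{|\xi|}r\log\frac{2r}{|\xi|}$ for $|\xi|\le r$. ∎

### Minimizers

Let $u$ be as in Theorem 1 and put $\mu=-2\Delta^2u$. Minimality reads
$$\langle\mu,\phi\rangle\le\int|\Delta\phi|^2+\int\big(\mathcal B_\varepsilon(u+\phi)-\mathcal B_\varepsilon(u)\big),\qquad\phi\in C_c^\infty(B_4).\tag{2}$$
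Small nonpositive $\phi$ show that $\mu$ is a nonnegative measure.

Write $\mathcal B_\varepsilon(t)=\int\chi_{\{t>a\}}\,d\pi_\varepsilon(a)$, where $\pi_\varepsilon$ is a probability measure on $[0,\varepsilon]$. If $B_{2r}(x)\Subset B_4$ and $t>0$, then (2), with $t$ times a standard cutoff, gives
$$\mu(B_r(x))\le Ctr^{n-4}+\frac1t\sup_a\big|\{a<u\le a+t\}\cap B_{2r}(x)\big|.\tag{3}$$
Taking $t=r^2$, we see that $\nu=\mu|_{B_2}$ satisfies Lemma 4 with $m_0=C$. The function $H=u-\Phi*\nu$ is biharmonic in $B_2$, so $\|H\|_{C^3(B_{3/2})}\le C$. In particular $u$ is $C^1$, and $\mu$ is supported in $\{0\le u\le\varepsilon\}$. Letting $t\to0$ in (3) gives, for a unit vector $e$,
$$\partial_eu\ge b>0\text{ in }B_{2r}(x)\quad\Longrightarrow\quad\mu(B_r(x))\le Cr^{n-1}/b.\tag{4}$$

For $x\in B_{3/2}$ define $A(x,r)=D^2H(x)+A_\nu(x,r)$ and
$$M(x,r)=1+\int\max\{r,|x-y|\}^{2-n}d\nu(y)=1+(n-2)\int_r^\infty m(x,s)\frac{ds}s.$$
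We allow $r=0$ in $M$. By (1) and $m\le C$, we have $|D^2u|\le CM(\cdot,0)$ a.e., and
$$0\le-r\partial_rM=(n-2)m\le C,\qquad r|\nabla_xM|\le C,\qquad M(x,1)\le C,\tag{5}$$
$$|A|\le CM,\qquad|\operatorname{tr}A-2\kappa M|\le C,\qquad A\le\big(\tfrac12\operatorname{tr}A+C\big)I.\tag{6}$$
By (6), when $M$ is large, **the two largest eigenvalues of $A$ are at least $cM$**.

If $\varepsilon>0$, then $\mu=\beta_\varepsilon(u)\,dx$. So $m(x,r)\le Cr^2/\varepsilon$, and
$$M(x,0)\le M(x,\sqrt\varepsilon)+C.\tag{7}$$

**Proposition 5.** For $x\in B_1$ and $r>0$, $m(x,r)\le C/M(x,r)$.

*Proof.* For $k\ge3$ let
$$\omega_k=\sup\{m(x,r):|x|\le1+2^{-k},\ M(x,r)\ge2^k\},$$
with $\sup\emptyset=0$. Take $k$ large and such a pair $(x,r)$ with $m=m(x,r)>0$. Put $R=2^kr$. By (5),
$$M(y,s)\ge2^k-Ck\ge2^{k-1}\qquad\text{for }|y-x|\le R,\ s\le R.$$
Here $R\le2^{-k}$, because $M(x,2^{-k})\le Ck$. Hence $m(y,s)\le\omega_{k-1}$ for these $y,s$.

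Set $E=\omega_{k-1}+2^{-k}$. By Lemma 4(ii), in $B_{2r}(x)$ the function $u$ is within $CEr^2$ of a quadratic polynomial $p$ with Hessian $A(x,2r)$. This Hessian is at least $c2^k$ on some two-dimensional plane. On each parallel plane, $\{a<p\le a+\ell\}$ has area at most $C2^{-k}\ell$. Thus (3), with $t=\vartheta mr^2$, gives
$$m\le C\vartheta m+C2^{-k}\,\frac{\vartheta m+E}{\vartheta m}.$$
Fix $\vartheta$ small. Since $m\le E$, we get $m^2\le C2^{-k}E$. So $a_k=2^k\omega_k$ satisfies $a_k^2\le C(a_{k-1}+1)$ and is bounded. Together with $m\le C$, this proves the claim. ∎

*Proof of Theorem 1(b).* Proposition 5 gives $-r\partial_r(M^2)\le C$. Therefore
$$M(x,r)^2\le C\log(2/r)\qquad(x\in B_1,\ r\le1).\tag{8}$$
Lemma 4(ii) with $r=|x-y|$ gives $|\nabla u(x)-\nabla u(y)|\le CrM(x,r)$. Now use (7) and (8). ∎

## 3. Scales at which the Hessian is large

At such a scale $u$ is nearly a convex quadratic on each of a family of parallel planes. The area of its sublevel sets in each plane is then nearly a convex function of the level, with a corner at the minimum. Minimality limits how many of these corners can lie near level zero.

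### Rescaling

Let $x_0\in B_{1/2}$ and $R>0$, and write $M=M(x_0,R)$. A small $\delta>0$ will be fixed in Proposition 7. The constants in this section do not depend on $\delta$, and $M$ is assumed large depending on $\delta$. Put
$$\lambda=M^{-2},\qquad r_0=e^{-\delta/\lambda},\qquad\hat\varepsilon=\frac{\varepsilon}{MR^2},$$
$$v(x)=\frac{u(x_0+Rx)}{MR^2},\qquad\hat A(x,r)=\frac{A(x_0+Rx,Rr)}M.$$
Then $v$ is a local minimizer of $\int|\Delta v|^2+\lambda\mathcal B_{\hat\varepsilon}(v)$.

By (8), $R\le2e^{-cM^2}$. By (5), $M(Y,s)\ge M-C\log M\ge M/2$ whenever $|Y-x_0|\le MR$ and $s\le MR$. For these $Y,s$, Proposition 5 gives $m(Y,s)\le C/M$. Lemma 4(ii) now yields
$$|\nabla v(x+\xi)-\nabla v(x)-\hat A(x,r)\xi|\le C\lambda r\qquad(x\in B_2,\ |\xi|\le r\le6).\tag{9}$$
Comparing two instances of (9), we get
$$|\hat A(x,r)-\hat A(x',r')|\le C\lambda r/r'\qquad\text{if }B_{r'}(x')\subset B_r(x).\tag{10}$$
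Let $A_0=\hat A(0,6)$. Iterating (10) dyadically, and integrating $m\le C/M$, gives
$$|\hat A(x,r)-A_0|\le C\delta,\qquad M(x_0+Rx,Rr)\le2M\qquad(x\in B_2,\ r_0^2\le r\le6).\tag{11}$$

Suppose that $x\in B_2$ and $|\nabla v(x)|\ge b$, where $r_0\le b\le1$. By (9) and (11), some directional derivative of $v$ is at least $b/2$ on $B_{4cb}(x)$. By (4), Lemma 4(iii) applies to $\nu|_{B_{cRb}(x_0+Rx)}$ with $K=C/M$. Consequently $v$ is $C^2$ near $x$, and
$$|D^2v(x)-\hat A(x,b)|\le C\lambda,\qquad M(x_0+Rx,0)\le3M.\tag{12}$$

For the rest of this section we assume
$$|v(0)|\le Cr_0^2,\qquad|\nabla v(0)|\le r_0,\qquad\hat\varepsilon\le r_0^2.\tag{13}$$
This is trivial if $\varepsilon=0$ and $u,\nabla u$ vanish at $x_0$. **It also holds whenever $M(x_0,0)>3M$.** Indeed, (12) then gives the gradient bound, and (7) and (11) give $\sqrt\varepsilon\le Rr_0$. Also $B_{Rr_0}(x_0)$ meets $\operatorname{supp}\mu$, since otherwise $M(x_0,0)=M(x_0,Rr_0)\le2M$. As $|\nabla v|\le Cr_0$ on $B_{r_0}$, the bound on $v(0)$ follows.

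Rotate so that $A_0$ is diagonal with decreasing entries, and write $x=(y,z)\in\mathbb R^2\times\mathbb R^{n-2}$. The first two entries are at least $c$. For small $\delta$, estimates (9), (11) and (13) give
$$c|y|^2-C|z|^2-Cr_0^2\le v(y,z)\le C(|y|^2+|z|^2+r_0^2)\quad\text{in }B_4.\tag{14}$$
Fix a small $c_1>0$ such that, for $|z|\le c_1$, we have $v(0,z)<c_1$, and $v(y,z)>c_1$ when $\frac14\le|y|\le1$. For these $z$ define
$$h(z)=-\min_{|y|\le1}v(y,z),$$
$$D_z(s)=\int_{|y|<1}\big[2\mathcal B_{\hat\varepsilon}(v)-\mathcal B_{\hat\varepsilon}(v+s)-\mathcal B_{\hat\varepsilon}(v-s)\big](y,z)\,dy.$$

### The estimate on one plane

**Lemma 6.** For $|z|\le c_1$ and $0<s\le c_1/2$,
$$D_z(s)\ge c\,(s-|h(z)|)_+-C\lambda\frac{s^2}{s+|h(z)|}-Cr_0^2.$$

*Proof.* Let $y_z$ be a minimum point, so $|y_z|<\frac14$. For $|y|\le\frac34$ put $F(y)=v(y_z+y,z)+h(z)$. Then $F\ge0$, $F(0)=0$ and $\nabla F(0)=0$. Let $E_r$ be the upper left $2\times2$ block of $\hat A((y_z,z),r)$. For $r_0\le r\le6$,
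$$cI\le E_r\le CI,\qquad|\nabla F(y)-E_ry|\le C\lambda r\quad(|y|\le r).\tag{15}$$
In polar coordinates $(\rho,\theta)$, it follows that $F\simeq\rho^2$ and $F_\rho\simeq\rho$ for $\rho\ge r_0$. For $\rho\le r_0$ we have $F\le Cr_0^2$.

Let $S(\ell)$ be the area of $\{F\le\ell\}$. Then $D_z(s)$ is an average, over $k\in[h(z),h(z)+\hat\varepsilon]$, of
$$\mathcal D=S(k+s)+S(k-s)-2S(k).$$
All the sublevel sets involved lie in $\{|y|<\frac12\}$. Both $(s-|k|)_+$ and $s^2/(s+|k|)$ are 1-Lipschitz in $k$, and $\hat\varepsilon\le r_0^2$. So it suffices to prove the inequality for $\mathcal D$, with $k$ in place of $h(z)$.

If $k<-2s$, then $\mathcal D=0$ and the inequality holds. Let $K$ be a large constant. If $s+k_+\le Kr_0^2$, all terms are $O(r_0^2)$. Otherwise there are two cases.

*Case $|k|\le2s$.* Choose $r=C\sqrt s$ so that $\{F\le3s\}$ and $\{E_ry\cdot y\le8s\}$ lie in $\{|y|<r\}$. We have $r\le\frac34$ if $c_1$ is small. On this disc, $F=\frac12E_ry\cdot y+O(\lambda s)$. Hence
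$$S(\ell)=\frac{2\pi\ell_+}{\sqrt{\det E_r}}+O(\lambda s)\qquad(\ell\le3s),$$
and $\mathcal D\ge c(s-|k|)_+-C\lambda s$.

*Case $k>2s$.* For $|\ell-k|\le s$, the set $\{F=\ell\}$ is a radial graph $\rho=\rho(\ell,\theta)\simeq\sqrt k$. On it $F_\rho\ge c\rho\ge r_0$, if $K$ is large. By (12) and (10), $F$ is $C^2$ near this curve and $|D^2F-E_{2\rho}|\le C\lambda$ on it. With (15), this gives $|F_\rho-\rho F_{\rho\rho}|\le C\lambda\rho$. Differentiating $S=\frac12\int\rho^2d\theta$ twice,
$$|S''(\ell)|=\left|\int_0^{2\pi}\frac{F_\rho-\rho F_{\rho\rho}}{F_\rho^3}\,d\theta\right|\le\frac{C\lambda}k.$$
So $\mathcal D\ge-C\lambda s^2/k$. ∎

### The consequence of minimality

**Proposition 7.** If $\delta$ is small enough, $M$ is large and (13) holds, then:

(a) $\big|\{|z|\le c_1/2:|h(z)|\le r_0\}\big|\le Cr_0/\lambda$.

(b) If $n=4$, then $\big|\{|z|\le r_0^{1/4}:|h(z)|\le r_0\}\big|\le Cr_0/\delta$.

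*Proof.* Let $Q=\{|y|<1,\ |z|<c_1\}$. We shall choose a cutoff $\psi(z)$. For each $t\in[r_0,c_1/4]$ we shall also choose $\psi_t(z)$ and $\phi_t\in C_c^\infty(Q)$. All three take values in $[0,1]$, and:

- $\psi_t=\psi$ outside a set of measure at most $Ct$;
- $\phi_t(y,z)=\psi_t(z)$ on $Q\cap\{v\le3t\}$;
- $\int|\Delta\phi_t|^2\le\Lambda$, with $\Lambda$ independent of $t$.

Given these, set
$$g(t)=\frac1t\int_{\{|h|\le t\psi\}}\psi\,dz\le\frac Ct,\qquad G=\sup_{t\ge r_0}g(t)<\infty.$$
Compare $v$ with $v\pm2t\phi_t$ and add the two inequalities. The potential terms cancel where $v>3t$, so
$$\int D_z(2t\psi_t(z))\,dz\le8t^2\Lambda/\lambda.$$
Apply Lemma 6. Replacing $\psi_t$ by $\psi$ in its right-hand side costs $O(t^2)$ after integration. Also $\int(2t\psi-|h|)_+\ge t^2g(t)$ and $r_0\le t$. Hence
$$g(t)\le C\Big(\frac\Lambda\lambda+1\Big)+C\lambda\int_{\{\psi>0\}}\frac{\psi^2}{t\psi+|h|}\,dz.$$
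Split the last integral into the regions $|h|\le t\psi$ and $2^{j-1}t\psi<|h|\le2^jt\psi$, $j\ge1$. It is at most
$$2\sum_{j\ge0}g(2^jt)\le CG\log(1/r_0)+C=C\delta G/\lambda+C.$$
Since $g\le C$ for $t\ge c_1/4$, we obtain $G\le C(\Lambda/\lambda+1)+C\delta G$. **Now fix $\delta$** small enough to absorb the last term. Then
$$g(r_0)\le C(\Lambda/\lambda+1).\tag{16}$$

For (a), let $\psi_t=\psi$ be a standard cutoff equal to $1$ for $|z|\le c_1/2$. Take $\phi_t=\psi(z)\eta(y)$, where the cutoff $\eta$ equals $1$ for $|y|\le\frac14$. Then $\Lambda=C$, and (16) gives (a).

For (b), let $\zeta:\mathbb R\to[0,1]$ be smooth, zero on $(-\infty,1]$ and one on $[2,\infty)$. Put
$$T=\tfrac18\log(1/r_0),\qquad\Psi(r)=\zeta\big(T^{-1}\log(1/r)\big),\qquad\psi(z)=\Psi(|z|).$$
Thus $\Psi=1$ for $r\le r_0^{1/4}$ and $\Psi=0$ for $r\ge r_0^{1/8}$.

Fix a smooth positive $\vartheta_0$ that is constant near $0$, with $\vartheta_0(r)=r$ for $r\ge1$. Put $d(z)=\sqrt t\,\vartheta_0(|z|/\sqrt t)$. By (14), there is a constant $K\ge1$ such that $|y|\le Kd(z)$ on $Q\cap\{v\le3t\}$. Fix a smooth positive $\vartheta_1$ equal to $1$ on $[0,K]$, with $\vartheta_1(r)=r$ for $r\ge2K$. Set
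$$Z(y,z)=d(z)\,\vartheta_1\big(|y|/d(z)\big),\qquad\psi_t=\Psi(d),\qquad\phi_t=\Psi(Z).$$
Then $\psi_t=\psi$ outside a disc of area $\pi t$, and $\phi_t=\psi_t$ where $|y|\le Kd$. Moreover $Z\simeq|x|+\sqrt t$ and $|\nabla Z|+Z|D^2Z|\le C$. Since $n=4$,
$$\int|\Delta\phi_t|^2\le\frac C{T^2}\int_{\{r_0^{1/4}\le Z\le1\}}Z^{-4}\,dx\le\frac CT\le\frac{C\lambda}\delta.$$
Now (16) gives (b). ∎

## 4. Proof of Theorem 1(a)

Let $n=4$. We prove the stronger statement
$$M(x,0)\le C\qquad(x\in B_{1/2}).\tag{17}$$
Otherwise there are minimizers $u_j$, with parameters $\varepsilon_j$, and points $x_j\in B_{1/2}$ such that $M_j(x_j,0)\ge10K_j$ for finite numbers $K_j\to\infty$. We usually omit the index $j$.

**Choice of scale.** Take $s$ with $M(x_j,s)=K_j$. The measure $\nu$ has no atoms and $M(x_j,0)>K_j$. So $\overline{B_s(x_j)}$ contains points of $\operatorname{supp}\nu$ other than $x_j$. Let $d>0$ be the largest distance from $x_j$ of such a point. Then
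$$K_j\le M(x_j,d)\le K_j+d^{-2}\nu(\overline{B_d(x_j)})\le K_j+C.$$
By continuity, choose $R>d$ with
$$R\exp\big(-\delta M(x_j,R)^2/2\big)=d.$$
Write $M=M(x_j,R)$. By (5), $K_j\le M+C\delta M^2$, so $M\to\infty$. Also $M\le K_j+C$, so $M(x_j,0)>3M$. Thus Section 3 applies at $(x_j,R)$, including (13), and $\varrho:=\sqrt{r_0}=d/R$.

**The limit.** By (9)–(11) and (13), a subsequence of $\varrho^{-2}v(\varrho x)$ converges locally uniformly in $\mathbb R^4$ to
$$p(x)=\tfrac12A_*x\cdot x,\qquad A_*=\lim\hat A(0,\varrho).$$
The form $p$ is uniformly convex in $y$, and (6) gives
$$A_*\le\tfrac12(\operatorname{tr}A_*)I.\tag{18}$$
By the choice of $d$, we have $0\le v\le\hat\varepsilon\le\varrho^4$ at some point of $\partial B_\varrho$. Hence $p$ vanishes at a unit vector.

Let $q(z)=\min_yp(y,z)$, a quadratic form on $\mathbb R^2$. By (14), the minimum points of $v(\cdot,z)$ satisfy $|y_z|\le C(|z|+r_0)$. Therefore $-\varrho^{-2}h(\varrho z)\to q(z)$ for every $z$. Proposition 7(b) and Fatou's lemma give
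$$\big|\{z\in\mathbb R^2:|q(z)|<1\}\big|\le C/\delta.$$
This area is infinite for a degenerate or indefinite form, so $q$ is definite.

If $q$ is positive definite, then so is $p$. This is impossible because $p$ vanishes at a unit vector. If $q$ is negative definite, then $A_*$ has two negative eigenvalues. The sum of its other two eigenvalues then exceeds its trace, contradicting (18). This proves (17). ∎

## 5. Proof of Theorem 2

Navier minimality gives $\int\Delta u\,\Delta\phi\le0$ for $0\le\phi\in W^{2,2}\cap W^{1,2}_0$. Solving $-\Delta\phi=g$ for arbitrary smooth $g\ge0$ shows that $\Delta u\ge0$, as in [3]. From now on we use only that $u\not\equiv0$ is a subharmonic local minimizer, so we may add dummy variables.

By (2),
$$|\{0<u<\varphi\}|\le\int|\Delta\varphi|^2+\int\varphi\,d\mu\qquad(0\le\varphi\in C_c^\infty).\tag{19}$$
If a Lipschitz function $f$ takes both signs in a ball $B$, integration along parallel segments gives
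$$|\{0<f<t\}\cap B|\ge ct\qquad\text{for small }t>0.\tag{20}$$

Since $\Delta u$ is nonnegative and superharmonic, it either vanishes identically or is locally bounded below by positive constants. In the first case, $u$ would change sign near any zero. Then (19), with $\mu=0$ and $\varphi$ equal to $t$ times a cutoff, would contradict (20). So $u$ has no zeros in that case, and for (a) we may assume the second alternative.

All assertions are local and invariant under quadratic rescaling. We may therefore work in $B_{1/2}$, in the setting of Section 2.

### Points of $\Sigma$ where $M(x_0,0)<\infty$

Here $m(x_0,r)\to0$ and $A(x_0,r)$ has a limit $A_*$ as $r\to0$. For $|\xi|\le r$ and $s\le6r$,
$$m(x_0+\xi,s)\le C\min\{1,(r/s)^{n-2}m(x_0,7r)\}.$$
So the error in Lemma 4(ii) is $o(r)$. It follows that
$$r^{-2}u(x_0+rx)\to p(x)=\tfrac12A_*x\cdot x\quad\text{in }C^1_{\rm loc},$$
and $\Delta p>0$. Rescaling (19) and using Fatou's lemma, we get
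$$|\{0<p<\varphi\}|\le\int|\Delta\varphi|^2\qquad(0\le\varphi\in C_c^\infty(\mathbb R^n)).\tag{21}$$
In particular $|\{0<p<t\}\cap B_1|\le Ct^2$. By (20), $p\ge0$. If $p$ has rank $k$, this measure is at least $ct^{k/2}$, so $k\ge4$.

If $n=4$, then $p$ is positive definite. Take $\varphi=t\Psi(|x|)$ in (21), where $\Psi$ is the logarithmic cutoff above with arbitrary $T\ge1$. Letting $t\to0$ gives $|\{0<p<1\}|\le C/T$, which is false for large $T$. Together with (17), this proves that $\Sigma=\emptyset$ for $n\le4$.

If $n\ge5$, points $x\in\Sigma$ near $x_0$ satisfy $A_*(x-x_0)=o(|x-x_0|)$. So there are an integer $j$, and a plane $V$ in a fixed countable dense family of $(n-4)$-planes, such that
$$|\Pi_{V^\perp}(x-x_0)|\le|\Pi_V(x-x_0)|\qquad\text{for all }x\in\Sigma\cap B_{1/j}(x_0).$$
The points $x_0$ with given $(j,V)$ lie locally on a Lipschitz graph over $V$. Thus this part of $\Sigma$ has dimension at most $n-4$.

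### Points of $\Sigma$ where $M(x_0,0)=\infty$

Fix $d>n-4$ and put $c_2=c_1/4$. Let $x_0\in\Sigma\cap B_{1/2}$ with $M(x_0,R)$ large, and let $S\subset\Sigma\cap B_{c_2R}(x_0)$. Rescale as in Section 3 and put $\varrho=\sqrt{r_0}$. Take a maximal $\varrho$-separated subset $\{(y_i,z_i)\}$ of the rescaled set $S$.

Estimate (14) holds, with the same proof, centered at each $(y_i,z_i)$. It gives $|y_i-y_k|\le C|z_i-z_k|+Cr_0$, so the $z_i$ are $c\varrho$-separated. It also gives $|h|\le r_0$ on $B_{c\varrho}(z_i)$. By Proposition 7(a), there are at most $C\lambda^{-1}\varrho^{4-n}$ points.

Now $\lambda^{-1}\varrho^{\,d+4-n}\to0$ as $\lambda\to0$. Hence there is $M_d$ with the following property. If $M(x_0,R)\ge M_d$, then $S$ is covered by balls $B_{c_2R_i}(x_i)$ with $x_i\in S$ and $\sum R_i^d\le R^d/2$.

Since $M$ increases as the radius decreases, this covering can be iterated on
$$S_j=\{x\in\Sigma\cap B_{1/2}:M(x,1/j)\ge M_d\}.$$
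It gives $\mathcal H^d(S_j)=0$. The sets $S_j$ cover the points under consideration, so (a) is proved.

### Regularity away from $\Sigma$

By Theorem 1(b), $u_j\to u$ in $C^1_{\rm loc}$. We allow the constant sequence $u_j=u$, $\varepsilon_j=0$. Near a point where $u\ne0$, the $u_j$ are eventually biharmonic, and interior estimates apply.

Near a zero outside $\Sigma$, we have $\partial_eu_j\ge b>0$ for large $j$. By (4) and Lemma 4(iii), the $u_j$ are bounded in $C^{2,\alpha}$ there. Moreover
$$-2\Delta^2u_j=\int\Big(|\nabla u_j|^{-1}\mathcal H^{n-1}|_{\{u_j=a\}}\Big)\,d\pi_{\varepsilon_j}(a).$$
For $\varepsilon_j>0$ this is the coarea formula. For $\varepsilon_j=0$ it follows from (2) with $\pm t\phi$, $t\to0$.

Thus, locally and up to a uniformly bounded biharmonic function, $u_j$ is an average of potentials $\Phi*(g\,\mathcal H^{n-1}|_\Gamma)$. The graphs $\Gamma$ are bounded in $C^2$, and the compactly supported densities $g$ are bounded in $C^1$.

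These potentials are bounded in $C^{2,1}$; compare [4]. Indeed, their Hessians are continuous by Lemma 4(iii). To bound the third derivatives at a small distance $d>0$ from $\Gamma$, replace $\Gamma$ by a tangent disc centered at the nearest point, and freeze $g$ there. The error is at most $C\int_{|y'|<1}|y'|^{2-n}dy'+C\le C$. The kernel $D^3\Phi$ is odd, so pairing $y'$ with $-y'$ bounds the flat integral by $C\int_{\mathbb R^{n-1}}d\,(d+|y'|)^{-n}dy'\le C$. This proves (c), the equation in (b), and $u\in C^{2,1}_{\rm loc}(\Omega\setminus\Sigma)$.

Finally we use the classical Schauder theorem for transmission problems. Suppose that $k\ge2$, $\Gamma\in C^{k,\alpha}$, $w\in W^{1,2}$ and $\Delta w=f+g\,\mathcal H^{n-1}|_\Gamma$. If $f$ is $C^{k-2,\alpha}$ up to $\Gamma$ on each side and $g\in C^{k-1,\alpha}$, then $w$ is locally $C^{k,\alpha}$ up to $\Gamma$ on each side.

Assume that $\Gamma=\{u=0\}$ is $C^{k,\alpha}$ and that $u$ is $C^{k,\alpha}$ on each side. This holds for $k=2$. Apply the theorem first to $\Delta u$, with $f=0$ and $g=-1/(2|\nabla u|)$. Then apply it to $\partial_iu$, with $f=\partial_i\Delta u$ and $g=0$. We find that $u$ is $C^{k+1,\alpha}$ on each side, and hence $\Gamma\in C^{k+1,\alpha}$. By induction $\Gamma$ is smooth. ∎

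## 6. Proof of Theorem 3

We construct a singular critical point and then prove that it minimizes. In this section $n\ge5$, constants depend only on $n$, and $N$ is large.

Use the coordinates $r=|x|$, $s=nx_n^2/r^2-1\in[-1,n-1]$ and $\omega\in S^{n-2}\times\{\pm1\}$. Then
$$P=-sr^2,\qquad dx=r^{n-1}w(s)\,dr\,ds\,d\omega,$$
where $d\omega$ is the invariant probability measure. The weight $w$ is smooth and positive on $\mathcal I=[-\frac12,3]$. We seek
$$u=r^2\big(\tau(r)-\sigma(r)s+W(r,s)\big).\tag{22}$$
Let $\mathcal K$ be the set of $W\in C((0,1];C^2(\mathcal I))$ with $|W|,|W_s|,|W_{ss}|\le1$. It is closed and convex for the topology of locally uniform convergence in $r$.

### Step 1. The quadratic part

Fix $W\in\mathcal K$. If $\sigma>N/2$ and $-\frac14<\tau/\sigma<\frac52$, then $\tau-\sigma s+W(r,s)$ has a unique zero $s=\xi\in\mathcal I$, and $|\sigma\xi-\tau|\le1$. Put
$$\rho=\frac{w(\xi)}{\sigma-W_s(r,\xi)}\simeq\frac1\sigma.$$
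In the variable $t=\log(1/r)$, solve
$$\dot\tau=\frac\kappa n\rho,\qquad\dot\sigma=\gamma\xi\dot\tau,\qquad(\tau,\sigma)|_{t=0}=(0,N).\tag{23}$$
The right-hand side is continuous, and $C^1$ in $(\tau,\sigma)$.

The function $\tau$ increases, and $\xi\ge0$ once $\tau\ge1$. Hence $\sigma\ge N-1$. If $\tau=2\sigma$, then $\xi>\frac32$, and $\gamma\ge\frac38$ gives $2\dot\sigma-\dot\tau>0$. So $0\le\tau\le2\sigma$ throughout. The solution is therefore global, with $\xi\in[-\frac14,\frac94]$ and $\rho\le C/N$.

Since $\sigma\le N+2\tau$, we have $\tau\to\infty$. Also
$$\frac d{dt}(\sigma^2-\gamma\tau^2)=2\gamma(\sigma\xi-\tau)\dot\tau=O(\dot\tau).$$
Thus $\sigma/\tau\to\sqrt\gamma$, $\xi\to\gamma^{-1/2}$, and $\tau\dot\tau$ has a positive limit depending only on $n$. Consequently
$$\tau\sim c_n\sqrt t,\qquad\sigma\sim c_n\sqrt{\gamma t}\qquad(t\to\infty).\tag{24}$$

### Step 2. The remainder

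Define a measure $\mu$ on $B_1$ by
$$\int\phi\,d\mu=\int_0^1\!\!\int\phi(r,\xi(r),\omega)\,\rho(r)\,r^{n-3}\,d\omega\,dr.$$
For each $r$, the orbit in this formula consists of two $(n-2)$-spheres of radius comparable to $r$. Hence
$$\mu(B_d(x))\le\frac CN\,\frac{d^{n-1}}{d+|x|}.\tag{25}$$
Let $V$ be the Green potential in $B_1$ of $\mu/2$. Solve $\Delta f=V$ with $f=0$ on $\partial B_1$, and put
$$u=NP+f-f(0).$$
This function depends only on $(r,s)$. Since $P$ is harmonic,
$$-2\int\Delta u\,\Delta\phi=\int\phi\,d\mu\qquad(\phi\in C^\infty(\overline{B_1}),\ \phi|_{\partial B_1}=0).\tag{26}$$

The average of $(\theta\cdot x)^2$ over unit vectors $\theta$ with $s(\theta)=\xi$ is $\frac{|x|^2}n-\frac{\xi P(x)}{n(n-1)}$. So (1) and (23) give
$$\tfrac12A_\mu(0,r)x\cdot x=\frac\kappa n\int_r^1\rho(r')\big(|x|^2+\gamma\xi(r')P(x)\big)\frac{dr'}{r'}=\tau|x|^2+(\sigma-N)P(x).$$
Set $\mathcal E_r(x)=r^{-2}u(rx)-\tau(r)|x|^2-\sigma(r)P(x)$. We claim that
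$$\|\mathcal E_r\|_{C^1(\overline{B_1})}+\|\mathcal E_r\|_{C^{2,1/2}(\overline{B_1}\setminus B_{1/2})}\le C/N\qquad(0<r\le1).\tag{27}$$

The Green function of the ball satisfies $G\le C|x-y|^{2-n}$ and $|\nabla_xG|\le C|x-y|^{1-n}$. Lemma 4(i) and $W^{2,q}$ estimates give $\|f\|_{C^1(\overline{B_1})}\le C/N$. By (25) and the proof of Lemma 4(iii), $\|V\|_{C^{1/2}(\overline{B_1}\setminus B_{1/8})}\le C/N$. Schauder estimates now give (27) for $r\ge\frac12$.

For $r<\frac12$, note that $f-\Phi*\mu$ is even, biharmonic and bounded by $C/N$ in $B_1$. It therefore contributes $O(1/N)$ to (27). Since $\Phi*\mu$ is even, Lemma 4(ii) gives the $C^1$ bound.

For the remaining bound, on $\{r/2\le|x|\le r\}$, split $\mu$ at $|y|=r/4$ and $|y|=2r$:

- The middle part satisfies Lemma 4(iii) with $K=C/N$.
- The potentials of the inner and outer parts have third derivatives $O(1/(Nr))$.
- Their Hessians are $O(1/N)$ and $A_\mu(0,r)+O(1/N)$, respectively.

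This proves (27).

Let $\widetilde W(r,s)$ be the restriction of $\mathcal E_r$ to the unit sphere. By (27), $W\mapsto\widetilde W$ maps $\mathcal K$ into itself for large $N$. Its image is relatively compact, since $\widetilde W,\widetilde W_s,\widetilde W_{ss}$ are uniformly Hölder on each $[r_1,1]\times\mathcal I$.

The map is also continuous. If $W_j\to W$, then $(\tau,\sigma,\xi,\rho)$ converge locally uniformly. So $\mu_j\rightharpoonup\mu$, and $f_j\to f$ uniformly by the $C^1$ bound. Compactness then gives $\widetilde W_j\to\widetilde W$ in $\mathcal K$.

The Schauder–Tychonoff theorem provides a fixed point. For it, (22) holds on $B_1\setminus\{0\}$, with $|W|\le1$ for all $s\in[-1,n-1]$. By (24) and (27), $u$ has the asymptotics stated in Theorem 3. Its boundary values are $NP+a$, with $a=-f(0)$.

### Step 3. Minimality

We claim that, for every $\phi\in C^\infty(\overline{B_1})$,
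$$|\{u+\phi>0\}|\ge|\{u>0\}|+\int\phi\,d\mu-\frac C{N^2}\int_{B_1}\Big(\frac{\phi^2}{|x|^4}+\frac{|\nabla\phi|^2}{|x|^2}+|D^2\phi|^2\Big).\tag{28}$$

Where $s\notin\mathcal I$, we have $|u|\ge cNr^2$. By Chebyshev's inequality, the part of this region where the sign changes has measure at most $CN^{-2}\int\phi^2|x|^{-4}$.

For the rest, fix $(r,\omega)$ and regard $U=u/r^2$ and $\varphi=\phi/r^2$ as functions of $s\in\mathcal I$. Put $b=\|\varphi\|_{C^1(\mathcal I)}$. We show that
$$\int_{\mathcal I}\big(\chi_{\{U+\varphi>0\}}-\chi_{\{U>0\}}\big)w\,ds=\rho\,\varphi(\xi)+O(b^2/N^2).\tag{29}$$
If $b\ge N/10$, both the left-hand side and $\rho\varphi(\xi)$ are $O(b^2/N^2)$. Otherwise $U+\varphi$ is strictly decreasing, and its zero $\xi'\in\mathcal I$ satisfies $|\xi'-\xi|\le2b/N$. Since $|U''|\le1$, Taylor's formula gives
$$\xi'-\xi=\frac{\varphi(\xi)}{|U'(\xi)|}+O(b^2/N^2).$$
The left-hand side of (29) is $\int_\xi^{\xi'}w$, and $\rho=w(\xi)/|U'(\xi)|$. So (29) follows.

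Now use $b^2\le C\int_{\mathcal I}(\varphi^2+\varphi_s^2+\varphi_{ss}^2)\,ds$ and integrate (29) against $r^{n-1}dr\,d\omega$. This proves (28).

**Since $n\ge5$**, the Hardy and Rellich inequalities bound the last integral in (28) by $C\|\phi\|^2_{W^{2,2}(B_1)}$.

Let $\phi$ vanish on $\partial B_1$, so that $\|\phi\|_{W^{2,2}}\le C\|\Delta\phi\|_2$, and let $0<\varepsilon\le1$. Apply (28) to $\phi-\varepsilon$, and use (26) and $\mathcal B_\varepsilon\ge\chi_{(\varepsilon,\infty)}$. For $N$ large we obtain
$$J_\varepsilon(u+\phi)\ge J_0(u)+\frac12\int|\Delta\phi|^2-C\varepsilon.\tag{30}$$
By density, this holds for all $\phi\in W^{2,2}\cap W^{1,2}_0$. Since $J_0\ge J_\varepsilon$, letting $\varepsilon\to0$ shows that $u$ is the unique Navier minimizer of $J_0$.

Finally, let $u^\varepsilon$ minimize $J_\varepsilon$ with the same datum. Then $J_\varepsilon(u^\varepsilon)\le J_0(u)$, so (30) gives $\|\Delta(u^\varepsilon-u)\|_2^2\le C\varepsilon$. By (27) and the divergence theorem, the mean of $\Delta u$ over $B_r$ is $2n\tau(r)+O(1)$. Taking $r=\varepsilon^{1/n}$ and using (24),
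$$\frac1{|B_r|}\int_{B_r}\Delta u^\varepsilon\ge2n\,\tau(r)-C\ge c\sqrt{\log(1/\varepsilon)}$$
for small $\varepsilon$. ∎
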